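\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\newtheorem{remark}{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Hp}{\mathbb{H}}
\newcommand{\Rey}{\mathrm{Re}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cD}{\mathcal{D}}

\begin{document}

\title{Sharp enstrophy growth in the axisymmetric\\ Navier--Stokes equations without swirl}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine, up to a numerical constant, the largest amplification of enstrophy in axisymmetric Navier--Stokes flows without swirl in $\R^3$. It is $\Rey^{2/3}$, where the Reynolds number $\Rey$ is formed from the initial energy, enstrophy, and maximal relative vorticity. This amplification is achieved by two thin vortex rings in head-on collision. They saturate the classical a priori bound for a time of order $\Rey^{1/3}$ and lose a fixed fraction of their energy in that time. No flow of this class can lose such a fraction in a time of smaller order.

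The cross-section of the rings is an eroding Sadovskii dipole. The main step is a time-averaged virial inequality, with an explicit constant, for planar Euler flows near this dipole. It shows that stretching amplifies the errors created by viscosity more slowly than viscosity itself gains strength.
\end{abstract}

\section{Introduction}

This paper concerns the Cauchy problem for the three-dimensional Navier--Stokes equations,
\begin{equation}\label{NS}
\left\{\begin{array}{l}
u_t+u\cdot\nabla u+\nabla p=\nu\Delta u,\quad \nabla\cdot u=0,\qquad \mbox{in } \R^3\times\R_+,\\
u|_{t=0}=u_0,
\end{array}\right.
\end{equation}
where $u_0$ belongs to every Sobolev space $H^m$ and is axisymmetric without swirl. In cylindrical coordinates, $u=u_re_r+u_ze_z$ and $\nabla\times u=\omega_\theta e_\theta$. The energy and the enstrophy are
$$
K=\frac12\int_{\R^3}|u|^2,\qquad E=\frac12\int_{\R^3}\omega_\theta^2 .
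$$
The solution is global and smooth, and $|\omega_\theta|/r$ never exceeds its initial supremum $M$ \cite{Lad,UY}. Since $\|\Delta u\|_{L^2}^2\ge 2E^2/K$, we have
\begin{equation}\label{rate}
\frac{dK}{dt}=-2\nu E,\qquad
\frac{dE}{dt}=\int_{\R^3}\frac{u_r}{r}\,\omega_\theta^2-\nu\|\Delta u\|_{L^2}^2\le 2M(KE)^{1/2}-\frac{2\nu E^2}{K}.
\end{equation}
The initial values $K_0$, $E_0$, and $M$ define a length, a time, and a Reynolds number,
$$
\lambda_0=\Big(\frac{K_0}{E_0}\Big)^{1/2},\qquad T_0=\frac{1}{M\lambda_0},\qquad \Rey=\frac{M\lambda_0^3}{\nu}.
$$
In these terms, (\ref{rate}) gives
\begin{equation}\label{apriori}
E(t)\le E_0\Big(1+\frac{t}{T_0}\Big)^2,\qquad E(t)\le E_0\max\{1,\Rey^{2/3}\},
\end{equation}
as well as the nonlocal bound
\begin{equation}\label{nonlocal}
E^{3/2}(t)-E_0^{3/2}\le \frac{M}{\nu}\big[K_0^{3/2}-K^{3/2}(t)\big].
\end{equation}

Lu and Doering \cite{LD} asked whether estimates of this kind are attained by actual flows. For the viscous Burgers equation, their instantaneous estimate is sharp, but its integrated form, which allows growth from $E_0$ to $E_0^3$, is not. Ayala and Protas \cite{AP} found the law $E_0^{3/2}$ numerically. Pelinovsky proved this growth with logarithmic losses in \cite{Pel}, starting from viscous shocks, and without them in \cite{Pel2}. The matching upper bound is due to Albritton and De Nitti \cite{AD}.

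The Burgers equation served in these works as a model for the three-dimensional problem, which has mostly been studied numerically \cite{AP2,KYP,Protas}. Without symmetry there may be no finite bound at all, since blowup for (\ref{NS}) has recently been announced by Alp\"oge and Buckmaster (see the account in \cite{Survey}). Flows without swirl form a class in which vortex stretching is present and the maximal growth is finite. The instantaneous maximizers computed in \cite{LD,AP2} are pairs of colliding vortex rings, which makes this class a natural one. We therefore consider the maximization problem
\begin{equation}\label{maxproblem}
A(\Rey)=\sup\Big\{\frac{E(t)}{E_0}:\ t>0,\ \mbox{$u_0$ as above, with Reynolds number }\Rey\Big\}.
\end{equation}

Earlier lower bounds for colliding rings concern the Euler equations. Childress \cite{Chi} and Childress, Gilbert, and Valiant \cite{CGV} predicted that the cores form a Sadovskii dipole, which sheds vorticity and shrinks like $R^{-3/4}$ while the radius $R$ of the rings grows like $t^{4/3}$. The upper bound $t^{4/3}$ was proved in \cite{LJ}, and slower growth in \cite{CJ,GMT,EY,CFQ}. An Euler flow with the rate $t^{4/3}$ was constructed very recently by a gluing method \cite{Rings}. These results do not decide (\ref{maxproblem}). A comparison with an Euler flow by Gronwall's inequality covers times at most logarithmic in $\Rey$, whereas the second bound in (\ref{apriori}) can only be reached at the time when viscosity has become a leading effect.

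We follow the viscous dipole up to that time and prove that $A(\Rey)\asymp\Rey^{2/3}$. Here $a\lesssim b$ means $a\le Cb$ with a numerical constant $C$, and $a\asymp b$ means $a\lesssim b\lesssim a$. The results are collected in Table I. In contrast with the Burgers equation, the bounds (\ref{apriori}) and (\ref{nonlocal}) lose only a constant factor.

\begin{center}
\begin{tabular}{|l|l|l|}
\hline
Initial condition & Time to lose a fixed fraction of $K_0$ & Maximal enstrophy\\
\hline
Any flow without swirl & $\gtrsim T_0\,\Rey^{1/3}$ & $\le E_0\,\Rey^{2/3}$\\
\hline
The rings (\ref{data}) & $\asymp T_0\,\Rey^{1/3}$ & $\asymp E_0\,\Rey^{2/3}$\\
\hline
\end{tabular}

\medskip
{\bf Table I:} Enstrophy growth for large $\Rey$.
\end{center}

The proof is a competition between two exponents. The Sadovskii dipole maximizes the planar energy for a given impulse and a given bound on the vorticity. Let $\delta$ be the relative deficit of energy in the cross-section of the rings. After an expansion by the factor $R$, viscosity creates deficit at the rate $R^{9/4}/\Rey$, and stretching amplifies the deficit that is already present. On average,
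\begin{equation}\label{heuristic}
\frac{d\delta}{d\log R}\le \alpha\,\delta+C\,\frac{R^{9/4}}{\Rey}.
\end{equation}
If $\alpha<9/4$, the dipole survives until $R\asymp\Rey^{4/9}$, when the enstrophy has grown by $R^{3/2}\asymp\Rey^{2/3}$. An unspecified constant $\alpha$ would not give the sharp law. We obtain an explicit one from a virial identity, although the dipole itself is not explicit.

The variational problem for the dipole comes from \cite{CJS,ACJSW}. See \cite{HT} for another construction and \cite{Rigid} for the geometry of the maximizers. Del Pino, Musso, and Wei proved nondegeneracy of a particular Sadovskii patch by interval arithmetic \cite{dPMW}, and deduced coercivity of the energy \cite{dPMW2}. We need these properties for a maximizer and prove them without computation. As in \cite{dPMW}, we use the dilation mode and a ground state argument for odd functions. Our treatment of even functions by nodal domains is in the spirit of \cite{FL}. Moment identities written in terms of the velocity, like the one in Section 6, were used in \cite{EY}, and mixed moments in \cite{CFQ}.

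Section 2 states the results. The planar maximizer is constructed in Section 3, and its second variation is studied in Section 4. Section 5 proves the virial inequality. Section 6 contains estimates for thin viscous rings, and Section 7 follows such rings over a bounded time interval. The main theorem is obtained by iteration in Section 8.

\section{Main results}

We begin with the planar problem. Let $\Hp=\{\xi=(x,y):y>0\}$ and let $\cH=\dot H^1_0(\Hp)$, with norm $\|\varphi\|=\|\nabla\varphi\|_{L^2}$ and inner product $\langle\cdot,\cdot\rangle$. Let $G$ be the Dirichlet Green operator of $-\Delta$ in $\Hp$. A vorticity $\omega$ has the stream function $\psi=G\omega$ and the velocity $(\psi_y,-\psi_x)$. We set
$$
e(\omega)=\|G\omega\|^2,\qquad I(\omega)=\int_\Hp y\,\omega,\qquad J(\omega)=\int_\Hp(\psi_y^2-5\psi_x^2),
$$
and consider the problem
\begin{equation}\label{planar}
e_*=\max\{e(\omega):\ 0\le\omega\le1,\ I(\omega)=1\}.
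\end{equation}
By dilation, $e(\omega)\le e_*I(\omega)^{4/3}$ whenever $0\le\omega\le 1$. An \emph{Euler flow} will mean a Yudovich solution of the Euler equations in $\Hp$ with $0\le\omega\le1$, finite circulation $\Gamma=\int\omega$, and finite impulse $I$. It conserves $\Gamma$, $I$, and $e$.

\begin{theorem}\label{thm1}
Problem (\ref{planar}) has a maximizer $\omega_*=1_\Omega$, with $\Omega$ open and bounded, which travels with the speed $W=\frac23e_*$ and has the following property. Let $\psi_*=G\omega_*$. There are $\eta_0,C>0$ such that, for every Euler flow with $I=1$ and $\|G\omega(0)-\psi_*\|\le\eta_0$, there is a $C^1$ function $X(t)$ with $|X(0)|\le C$ and
\begin{equation}\label{orbital}
\|G\omega(t)-\psi_*(x-X(t),y)\|+|X'(t)-W|\le C\sqrt D,\qquad D:=\tfrac12\big(e_*-e(\omega)\big),
\end{equation}
for all $t\ge0$. Moreover,
\begin{equation}\label{virial}
\int_0^LJ(\omega(t))\,dt\le 5DL+C(1+\Gamma)\qquad\mbox{for all }L>0.
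\end{equation}
\end{theorem}

\begin{remark}
At a fixed time, (\ref{orbital}) gives only $|J|\lesssim\sqrt D$. The number $5$ in (\ref{virial}) corresponds to $\alpha=5/4$ in (\ref{heuristic}). What matters for the application is that it is less than $9$.
\end{remark}

We now bend the dipole into a pair of rings of radius $1/\varepsilon$. Take $\zeta\in C_c^\infty(\Omega)$ with $\zeta\ge0$ and $\max\zeta=1$, and let
\begin{equation}\label{data}
\omega_\theta|_{t=0}=-\varepsilon r\,\big[\zeta(r-\varepsilon^{-1},z)-\zeta(r-\varepsilon^{-1},-z)\big].
\end{equation}
This vorticity is smooth and compactly supported. Our main result is the next theorem.

\begin{theorem}\label{thm2}
There is $c>0$ such that, for every sufficiently large $\Rey$, one can choose $\zeta$, $\varepsilon$, and $\nu$ so that the solution of (\ref{NS}) with the data (\ref{data}) has Reynolds number $\Rey$ and satisfies
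\begin{equation}\label{main}
E(t)\ge cE_0\Big(1+\frac t{T_0}\Big)^2\quad\mbox{for }0\le t\le T_*,\qquad\mbox{where } T_*\asymp T_0\,\Rey^{1/3}.
\end{equation}
In addition, $K(T_*)\le(1-c)K_0$ and $\|\omega_\theta(T_*)\|_{L^\infty}\ge c\,\Rey^{4/9}\|\omega_\theta(0)\|_{L^\infty}$.
\end{theorem}

\begin{corollary}
For large $\Rey$,
$$
\Rey^{2/3}\lesssim A(\Rey)\le\Rey^{2/3}.
$$
The bound (\ref{nonlocal}) is attained up to a constant factor. The shortest time in which a flow without swirl can lose the fraction $c$ of its energy is of order $T_0\,\Rey^{1/3}$.
\end{corollary}

\begin{proof}
The first two claims follow from (\ref{apriori}) and (\ref{main}), because $E_0^{3/2}\Rey=MK_0^{3/2}/\nu$. For the third, (\ref{rate}) and (\ref{apriori}) give $K_0-K(t)\le K_0(1+t/T_0)^3/\Rey$ for every solution.
\end{proof}

\begin{remark}
Any value of $\nu$ can be arranged by rescaling time. As in the Burgers problem, the extremal data depend on $\Rey$. We choose $\varepsilon$ by a compactness argument and have no estimate of its size. We do not prove that one fixed datum has amplification $\nu^{-2/3}$ as $\nu\to0$. We also do not determine the maximal growth when $M$ is left unconstrained.
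\end{remark}

\section{The Sadovskii dipole on the half-plane}

The Green function is $G(\xi,\xi')=\frac1{4\pi}\log\big(1+4yy'/|\xi-\xi'|^2\big)$. It satisfies
\begin{equation}\label{kernel}
|\nabla_\xi G|\le\frac1\pi\min\Big\{\frac1{|\xi-\xi'|},\frac{y'}{|\xi-\xi'|^2}\Big\},\qquad \xi\cdot\nabla_\xi G+\xi'\cdot\nabla_{\xi'}G=0 .
\end{equation}
Splitting the integral at $|\xi-\xi'|=a$ and optimizing in $a$, we get, for $\sigma$ of either sign,
\begin{equation}\label{basic}
\|\nabla G\sigma\|_{L^\infty}\lesssim\|\sigma\|_{L^\infty}^{2/3}I(|\sigma|)^{1/3},\qquad
e(\sigma)\le\|\nabla G\sigma\|_{L^\infty}I(|\sigma|)\lesssim\|\sigma\|_{L^\infty}^{2/3}I(|\sigma|)^{4/3}.
\end{equation}
We also use the standard lift to $\R^4=\R\times\R^3$, in which $y$ is the modulus of the second variable. Then $G\omega/y$ is the Newtonian potential of the density $\omega/y$. The mass and the Newtonian energy of this density are $4\pi I(\omega)$ and $4\pi e(\omega)$.

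\begin{lemma}\label{lem-exist}
Problem (\ref{planar}) has a maximizer $\omega_*$ such that $v=\psi_*/y$ is even in $x$, with $v_y<0$ in $\Hp$ and $v_x<0$ for $x>0$. Moreover, $\omega_*=1_\Omega$, where $\Omega=\{v>W\}$ is bounded and $W=\frac23e_*$.
\end{lemma}

\begin{proof}
Rearrange the density $\omega/y$ to be symmetric decreasing, first in $\R$ and then in $\R^3$. This preserves the mass and the bound $\omega/y\le1/y$. By the Riesz inequality, it does not decrease the energy. Take a maximizing sequence with these symmetries. For its terms, $\int y\omega\,dy\le1/(2L)$ when $|x|>L$, and the circulation in $y>L$ is at most $1/L$. By (\ref{kernel}), the parts of $\omega$ in these two regions have velocity $O(a+1/(aL))$ for every $a>0$. Their energy is therefore $O(L^{-1/2})$. On a bounded set the energy is weak-$*$ continuous. Hence a weak-$*$ limit $\omega_*$ has $e=e_*$ and $I\le1$, which forces $I=1$.

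The limiting density keeps its symmetries, and reflection in the Newtonian integral gives the signs of $v_x$ and $v_y$. By (\ref{basic}), $\nabla\psi_*$ and $v$ are continuous on $\overline\Hp$ and vanish at infinity. Since $e$ is convex, $\omega_*$ maximizes $\int vy\omega$ under the constraints of (\ref{planar}). The level sets of $v$ are null, so $\omega_*=1_{\{v>W\}}$ for some $W>0$. Thus $a\mapsto\int(\psi_*-Wy)\,\omega_*(\xi/a)$ is maximal at $a=1$. By the identity in (\ref{kernel}), its derivative there is $2e_*-3W$.
\end{proof}

Put $\Psi_*=\psi_*-Wy=y(v-W)$. Since $\omega_*$ is a function of $\Psi_*$, it travels with speed $W$. The free boundary $\Sigma=\{v=W\}\cap\Hp$ is a $C^1$ arc. We write it as $x=\pm l(y)$, $0<y\le h$, or as $y=f(x)$, $|x|<x_c$. Its endpoints $(\pm x_c,0)$ will be called the \emph{corners}, and the line $y=0$ the \emph{wall}. Differentiating $1_\Omega$ in $x$ gives
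\begin{equation}\label{vx}
-v_x(\xi)=\frac1y\int_0^h\big[G(\xi,(l(y'),y'))-G(\xi,(-l(y'),y'))\big]\,dy'.
\end{equation}
Away from the corners, $v$ is smooth up to the wall. Also $|\xi||\nabla v|\to0$ at infinity. The wall velocity $V(x)=v(x,0)$ is positive and H\"older continuous of every order less than one, and $V(x_c)=W$. By (\ref{vx}), $V'<0$ on $(0,\infty)\setminus\{x_c\}$, and $-V'\sim2/(\pi x^3)$ as $x\to\infty$. Integration by parts gives $\frac12\int V^2dx=\int_\Omega\partial_y\psi_*=W|\Omega|=W\int V\,dx$. This yields the known inequality (see \cite{ACJSW})
\begin{equation}\label{twoW}
V(0)>2W .
\end{equation}

\begin{lemma}\label{lem-corner}
Let $d=|\xi-(x_c,0)|$. As $d\to0$,
$$
v_y=O(1),\qquad -v_x=\Big(\frac1\pi+o(1)\Big)\log\frac1d,\qquad v-W=(1+o(1))\,(x-l(y))\,v_x .
$$
Moreover, $l'(y)\to0$ as $y\to0$.
\end{lemma}

\begin{proof}
We have $y^2v_y=\int(y\partial_yG-G)\,\omega_*(\xi')\,d\xi'$. The region $|\xi-\xi'|\le2y$ contributes $O(y^2)$. Outside it, Taylor's formula and the oddness of $G$ in $y$ give
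$$
|y\partial_yG-G|\lesssim y^3y'|\xi-\xi'|^{-4}\lesssim y^3|\xi-\xi'|^{-3},
$$
which also contributes $O(y^2)$. Hence $v_y$ is bounded.

For $x>0$ the integrand in (\ref{vx}) is positive. Its part with $h/3<y'<h/2$ shows that $-v_x\gtrsim1$ near the corner. Thus $l'=-v_y/v_x$ is bounded near $y=0$. Fix a large number $a$. The second term in (\ref{vx}), and the ranges $y'<ad$ and $y'>1/a$ in the first, contribute $O_a(1)$. For $ad<y'<1/a$, the first term divided by $y$ is comparable to $1/y'$. Hence $-v_x\to\infty$ and $l'\to0$. Consequently that term is $(1+o(1))/(\pi y')$, where $o(1)\to0$ as $a\to\infty$. This proves the formula for $v_x$.

On the segment from $(l(y),y)$ to $\xi$, the distance of $(x',y)$ from the corner is comparable to $y+|x'-l(y)|$. The mean of its logarithm over the segment is $\log d+O(1)$. Integrating $v_x$ gives the formula for $v-W$.
\end{proof}

\section{Second variation of the energy}

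Let $q=|\nabla\Psi_*|$ on $\Sigma$, so that $q\gtrsim y$. Integrals over $\Sigma$ are taken with respect to arclength. Define
$$
Q(\Phi)=\int_\Sigma\frac{\Phi^2}{q},\qquad Q_0(\varphi)=\min_{c\in\R}Q(\varphi+cy).
$$
Hardy's inequality and the Sobolev inequality in $\R^4$ give $\int\varphi^2/y^2\lesssim\|\varphi\|^2$ and $\int\varphi^4/y^2\lesssim\|\varphi\|^4$. Therefore
\begin{equation}\label{hardy}
\int_\Hp\frac{|\varphi|^3}{y^2}\lesssim\|\varphi\|^3,\qquad \int_0^\infty\sup_x\varphi^2\,\frac{dy}y\le2\int_\Hp\frac{|\varphi\varphi_x|}{y}\lesssim\|\varphi\|^2 .
\end{equation}
Near a corner, the measure in $Q$ is $dy/(y|v_x|)$, and $|v_x|\to\infty$. By (\ref{hardy}) and the compactness of traces, $Q$ and $Q_0$ are weakly continuous on bounded subsets of $\cH$.

For $0\le\omega\le1$ with finite impulse, we write
$$
\sigma=\omega-\omega_*,\qquad N=\int|\sigma||\Psi_*|=-\int\sigma\Psi_* .
$$
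Expanding the energy, we find
\begin{equation}\label{expand}
e(\omega)=e_*+2WI(\sigma)-2N+\|G\sigma\|^2 .
\end{equation}

\begin{lemma}\label{lem-dual}
Let $\Phi=\varphi+cy$ with $\|\varphi\|+|c|\le\lambda$. As $\lambda\to0$, uniformly in $\Phi$ and $\omega$,
$$
\int\sigma\Phi\le N+\tfrac12Q(\Phi)+o(\lambda^2).
$$
\end{lemma}

\begin{proof}
Let $\varsigma=-1$ in $\Omega$ and $\varsigma=1$ outside. Since $\sigma=\varsigma|\sigma|$ and $|\sigma|\le1$, it suffices to bound $\int(\varsigma\Phi-|\Psi_*|)_+$. Fix small numbers $\beta,\ell>0$ and a much smaller number $\eta>0$.

On $\{|v-W|\ge\eta\}$, and for $\lambda\le\eta/2$, the integrand is at most $4|\varphi|^3/(\eta y)^2$. By (\ref{hardy}), this set contributes $O(\lambda^3/\eta^2)$.

On $\{|v-W|<\eta,\ y<\ell\}$, Lemma \ref{lem-corner} gives $|\Psi_*|\ge\Lambda y\,\big||x|-l(y)\big|$, where $\Lambda\to\infty$ as $\ell\to0$. Integration in $x$ gives at most $2\sup_x\Phi^2/(\Lambda y)$. By (\ref{hardy}), this set contributes $O(\lambda^2/\Lambda)$.

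Cover the remaining set by segments $|s|\le w$ centered on $\Sigma$, horizontal on the sides and vertical on the top. Here $w\to0$ as $\eta\to0$. The two families overlap along arbitrarily short arcs, whose contribution to $Q(\Phi)$ is an arbitrarily small multiple of $\lambda^2$. On one segment, let $k=|\partial_s\Psi_*(0)|$ and $a^2=\int\Phi_s^2\,ds$. Then $k$ is bounded below for fixed $\ell$, and
$$
|\Psi_*|\ge(1-\beta)k|s|,\qquad|\Phi(s)-\Phi(0)|\le a|s|^{1/2}\le\beta k|s|+\frac{a^2}{4\beta k}.
$$
Because $\varsigma$ changes sign at $s=0$, the integral over the segment is at most
$$
\frac{\Phi(0)^2}{2(1-2\beta)k}+\frac{wa^2}{2\beta k}.
$$
Integrate over the segments. Apart from the overlap, the first term gives at most $Q(\Phi)/(2-4\beta)$. The second gives $O_{\beta,\ell}(w\lambda^2)$. Let $\lambda$, then $\eta$, and then $\beta,\ell$ tend to zero.
\end{proof}

\begin{lemma}\label{lem-nondeg}
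For every $\varphi\in\cH$ we have $Q_0(\varphi)\le\|\varphi\|^2$. Equality holds only for multiples of $\partial_x\psi_*$.
\end{lemma}

\begin{proof}
\emph{The inequality.} By density, take $\varphi\in C_c^\infty(\Hp)$. Let $\Phi=\varphi+cy$ attain $Q_0(\varphi)$, so that $\int_\Sigma\Phi y/q=0$. For $\omega=1_{\{\Psi_*+\lambda\Phi>0\}}$, the free boundary moves by $\lambda\Phi/q$ to first order. Dominated convergence applies at the corners because $|v_x|\gtrsim1$ there. Hence
$$
I(\sigma)=o(\lambda),\qquad\int\sigma\varphi=\lambda Q_0(\varphi)+o(\lambda),\qquad2N=\lambda^2Q_0(\varphi)+o(\lambda^2).
$$
Since $e(\omega)\le e_*(1+I(\sigma))^{4/3}=e_*+2WI(\sigma)+o(\lambda^2)$, formula (\ref{expand}) gives $\|G\sigma\|^2\le2N+o(\lambda^2)$. Combine this with $\|G\sigma\|^2\ge2\lambda\int\sigma\varphi-\lambda^2\|\varphi\|^2$.

\emph{The equation in the case of equality.} If equality holds, then
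$$
-\Delta\varphi=q^{-1}(\varphi+cy)\,\delta_\Sigma,\qquad\int_\Sigma(\varphi+cy)\,y/q=0.
$$
Let $n$ be the outer normal on $\Sigma$. The function $\psi_1=2\psi_*-\xi\cdot\nabla\psi_*\in\cH$ satisfies $-\Delta\psi_1=(\xi\cdot n)\delta_\Sigma$, and $\psi_1=Wy+q\,\xi\cdot n$ on $\Sigma$. Computing $\langle\varphi,\psi_1\rangle$ from each of the two equations, we get $0=c\int_\Sigma y\,\xi\cdot n=3c$. Thus equality is equivalent to
\begin{equation}\label{null}
-\Delta\varphi=\frac\varphi q\,\delta_\Sigma,\qquad\int_\Sigma\frac{\varphi y}q=0 .
\end{equation}
Call the solutions of (\ref{null}) in $\cH$ \emph{null functions}. One of them is $\partial_x\psi_*$. Null functions are continuous in $\Hp$ and harmonic off $\Sigma$. If one vanishes on an open set, it vanishes on one side of $\Sigma$, hence on $\Sigma$, hence everywhere. The odd and even parts of a null function are null, so we treat them separately.

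\emph{Odd functions.} Here $Q_0=Q$. Given an odd null function, extend its positive and negative parts oddly from $x>0$. Both extensions give equality, so both are null, and one of them must vanish. Hence every odd null function has one sign in $x>0$. The space of such functions is therefore spanned by $\partial_x\psi_*$.

\emph{Even functions: nodal domains.} Suppose that $\varphi\ne0$ is even and null. We count nodal domains in $\Hp_+=\{x\ge0,\ y>0\}$. The restriction of $\varphi$ to a nodal domain, extended evenly, satisfies $Q=\|\cdot\|^2$. If there were three domains, a nontrivial combination of two such restrictions would satisfy the integral condition in (\ref{null}). It would be a null function vanishing on the third domain, which is impossible. So there are at most two.

The integral condition in (\ref{null}) says that $\varphi$ has no dipole term at infinity. Thus $y\varphi$ has mean zero on every large half-circle centered at the origin. It follows that there are exactly two domains, of opposite signs, and that both are unbounded. There cannot be three points with alternating signs on the axis $x=0$. Indeed, a path joining the outer two within their domain would cut off the middle one from infinity. Replacing $\varphi$ by $-\varphi$ if necessary, we may assume that every point of the axis with $\varphi>0$ lies below every point of the axis with $\varphi<0$.

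For $\tau\in\R$, every nodal domain of $\varphi_\tau=\varphi+\tau\partial_x\psi_*$ in $\Hp_+$ meets the axis. Otherwise, the restriction of $\varphi_\tau$ to that domain would extend to an odd null function. The domain would then be the whole open quadrant, and $\varphi$ would vanish on the axis. Since $\varphi_x$ also vanishes there, this would give $\varphi=0$.

Now define
$$
m(x)=\frac{\varphi_y(x,0)}{-V'(x)},\qquad x>0,\ x\ne x_c,
$$
so that $\partial_y\varphi_\tau(x,0)$ has the sign of $m(x)-\tau$. We claim that $m$ is nonincreasing. Suppose that $x_1<x_2$ and $m(x_1)<\tau<m(x_2)$. Then a path in $\{\varphi_\tau<0\}$ joins $(x_1,0)$ to the axis. A path in $\{\varphi_\tau>0\}$ joins $(x_2,0)$ to a lower point of the axis. These paths must cross, which proves the claim.

Evenness and (\ref{null}) give $\varphi_y(x,0)=O(x^{-4})$. Hence $m\to0$ at infinity, and $m\ge0$.

\emph{Even functions: an identity on the wall.} Let $P$ denote the Poisson extension from the wall. Then
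$$
\partial_y\Psi_*=P[V-W]+\psi_2,\qquad\psi_2=G\big[q^{-1}\partial_y\Psi_*\,\delta_\Sigma\big]\in\cH .
$$
Computing $\langle\varphi,\psi_2\rangle$ in two ways gives $\int_\Sigma P[V-W]\,\varphi/q=0$. On $\Sigma$ we have $P[|V-W|]\lesssim y^{1/2}$, and $Q(y^{1/2})<\infty$. Hence Fubini's theorem applies, and it turns this identity into
$$
0=\int_0^\infty\varphi_y(x,0)(V-W)\,dx=\int_0^\infty m\,|V'|\,(V-W)\,dx .
$$
Choose $m_c\ge0$ between the one-sided limits of $m$ at $x_c$. The last integral equals
$$
\int_0^\infty(m-m_c)(V-W)\,|V'|\,dx+\frac{m_c}2\big[(V(0)-W)^2-W^2\big].
$$
The integrand is nonnegative, and the bracket is positive by (\ref{twoW}). Hence $m\equiv0$. Then $\varphi$ has zero Cauchy data on the wall, so $\varphi=0$, a contradiction.
\end{proof}

Fix $\theta\in C_c^\infty(\Hp)$, odd in $x$, with $\int\omega_*\theta_x\ne0$.

\begin{lemma}\label{lem-coercive}
Let $0\le\omega\le1$, $I(\omega)=1$, and $\int\omega\theta=0$. If $\varphi=G\sigma$ is sufficiently small in $\cH$, then
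\begin{equation}\label{coercive}
D=N-\tfrac12\|\varphi\|^2,\qquad\tfrac12\|\varphi\|^2\le N\lesssim D .
\end{equation}
\end{lemma}

\begin{proof}
The identity is (\ref{expand}). We have $\langle\varphi,\theta\rangle=0$, while $\langle\partial_x\psi_*,\theta\rangle\ne0$. By Lemma \ref{lem-nondeg} and weak continuity, there is $\vartheta<1$ such that $Q_0\le\vartheta\|\cdot\|^2$ on the orthogonal complement of $\theta$. Apply Lemma \ref{lem-dual} to the function $\Phi=\varphi+cy$ that attains $Q_0(\varphi)$, noting that $|c|\lesssim\|\varphi\|$. Since $I(\sigma)=0$, we have $\int\sigma\Phi=\|\varphi\|^2$. Hence $N\ge(1-\vartheta/2-o(1))\|\varphi\|^2$, which proves the lemma.
\end{proof}

\section{Proof of Theorem \ref{thm1}}

Define $X(t)$ by the implicit function theorem from the condition $\int\omega(t)\,\theta(x-X,y)=0$. The function $t\mapsto G\omega(t)$ is continuous in $\cH$, and $D\lesssim\eta_0$ is conserved. By Lemma \ref{lem-coercive} and continuity, $X$ is defined for all times and (\ref{coercive}) holds in the frame moving with $X(t)$. We work in this frame from now on.

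Differentiating the condition on $X$ gives $X'\int\omega\theta_x=\int\omega(\theta_x\psi_y-\theta_y\psi_x)$. After integration by parts, the two integrals are a linear and a quadratic form in $\nabla\psi$ with coefficients in $C_c^\infty$. Therefore $|X'-W|\lesssim\|\varphi\|$, which completes the proof of (\ref{orbital}).

The stream function in the moving frame is
$$
\Psi=\Psi_*+\tilde\varphi,\qquad\tilde\varphi=\varphi-(X'-W)y .
$$
Interior estimates for the odd extension of $\varphi$ give $|\nabla\varphi|\lesssim a+\|\varphi\|/a$ for every $a>0$. Hence
\begin{equation}\label{sup}
\|\nabla\tilde\varphi\|_{L^\infty}\lesssim N^{1/4}.
\end{equation}

To prove (\ref{virial}), we subtract from $J$ the time derivative of a moment $\int F\omega$. The next lemma supplies the weight $F$.

\begin{lemma}\label{lem-F}
There is a bounded function $F\in C^1(\overline\Hp)$, with bounded gradient and equal to $F(x,0)$ outside a compact set, for which
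$$
Y=(4x-F_y,\ F_x-2y),\qquad b(x)=-F_x(x,0),\qquad\Theta=\frac{Y\cdot\nabla\Psi_*}{\Psi_*}
$$
have the following properties.
\begin{itemize}
\item[(i)] $\nabla\cdot Y=2$, and $|Y|\lesssim\operatorname{dist}(\xi,\Sigma)$ near $\overline\Sigma$.
\item[(ii)] $b>0$ for $|x|\ne x_c$, and $b=2\big||x|-x_c\big|$ near the corners.
\item[(iii)] $\Theta\le C-b/y$ in $\Hp\setminus\Sigma$. Moreover, $\limsup\Theta\le2$ at every point of $\overline\Sigma$ and at infinity.
\end{itemize}
\end{lemma}

\begin{proof}
The identity $\nabla\cdot Y=2$ holds in distributions for any $F$. We take $F$ odd in $x$ and put $s=x-l(y)$. Near the right side of $\Sigma$, including the corner, and near the top of $\Sigma$, we use respectively
\begin{align*}
F_1&=2xy+2\int_0^yl-s|s|-|\Omega|,& Y&=(2s-2|s|l',\ -2|s|),\\
F_2&=4xy-2\int_0^xf,& Y&=(0,\ 2(y-f(x))).
\end{align*}
These functions and their gradients agree on $\Sigma$. Joining them by a partition of unity therefore produces a convex combination of the two fields, plus $O(\operatorname{dist}(\xi,\Sigma)^2)$.

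Choose a bounded odd function $F_0(x)$ with bounded derivative. We require that it equal $F_1(x,0)$ near $x_c$, and that it be smooth with $F_0'<0$ for $|x|\ne x_c$. This is possible because $F_1(x_c,0)=-|\Omega|<0$. Pass to $F_0$ by a smooth cutoff outside a thin neighborhood of $\overline\Sigma$. Then (i) and (ii) hold, and the second component of $Y$ is $Y_2=-b+O(y)$.

We have $\Theta=Y_2/y+Y\cdot\nabla v/(v-W)$. For $F_2$, this tends to $2$ on $\Sigma$. For $F_1$,
$$
\Theta=-\frac{2|s|}y+\frac{2sv_x-2|s|(l'v_x+v_y)}{v-W}.
$$
This also tends to $2$ on $\Sigma$, where $l'v_x+v_y=0$. At the corner, Lemma \ref{lem-corner} gives $\Theta=2-b/y+o(1)$. Near the other points of the wall, $\Theta=-b/y+O(1)$. At infinity, $Y=(4x,-b-2y)$ and $\Theta=-2-b/y+o(1)$. This proves (iii).
\end{proof}

\emph{The virial identity.} Integration by parts gives $J(\omega)=\int\omega(6y\psi_y-2\psi)$. Expand this quadratic form at $\omega_*$, and use the identity in (\ref{kernel}) in the terms containing $\omega_*$. With $Z=(0,6y)-4\xi=(-4x,2y)$, we obtain
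$$
J(\omega)=\int_\Omega(Z\cdot\nabla\psi-2\psi)+\int\sigma(Z\cdot\nabla\psi_*-2\psi_*)+J(\sigma).
$$
Since $Z\cdot\nabla y=2y$, we may replace $\psi$ and $\psi_*$ by $\Psi$ and $\Psi_*$. The Euler equations give $\frac d{dt}\int F\omega=\int\omega\,(Y+Z)\cdot\nabla\Psi$. Furthermore,
$$
\int_\Omega(2\Psi+Y\cdot\nabla\Psi)=\int_{\partial\Omega}\Psi\,Y\cdot n=0,
$$
because $Y=0$ on $\Sigma$ and $\Psi=0$ on the wall. Finally, $J(\sigma)=6\int\sigma y\tilde\varphi_y-2\|\varphi\|^2$, because $I(\sigma)=0$.

Let $a$ be large, and let $\chi_a$ be a standard cutoff, equal to one for $|\xi|\le a$ and to zero for $|\xi|\ge2a$. Put $Y_a=Y-4(1-\chi_a)\xi$. The preceding formulas combine to give
\begin{equation}\label{identity}
J(\omega)-\frac d{dt}\int F\omega=\int|\sigma||\Psi_*|(2+\Theta)-2\|\varphi\|^2-\int\sigma\,Y_a\cdot\nabla\tilde\varphi+4\int\sigma\chi_a\,\xi\cdot\nabla\tilde\varphi .
\end{equation}

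\emph{The two remainders.} Let $N'=\int|\sigma||\Psi_*|(1+b/y)$. Away from the corners, Lemma \ref{lem-F} gives $|Y_a|\le C_a|\Psi_*|(1+b/y)$. At a small distance $d$ from a corner, Lemma \ref{lem-corner} gives $|\Psi_*|(1+b/y)\gtrsim|Y|\,d\log(1/d)$, and also $|Y|\lesssim d$. Separating the region $d<\ell$, we get
$$
\int|\sigma||Y_a|\le C_a\Big(\ell^3+\frac{N'}{\ell\log(1/\ell)}\Big).
$$
Take $\ell=(N/|\log N|)^{1/4}$ and use (\ref{sup}). Then the third term on the right of (\ref{identity}) is at most $C_a|\log N|^{-3/4}N'$.

In the last term, the part $(X'-W)\int\sigma\chi_ay=-(X'-W)\int\sigma(1-\chi_a)y$ is $O(N^{3/2})$. Integration by parts turns the other part into
$$
\int\sigma\chi_a\,\xi\cdot\nabla\varphi=\int\Big[(\nabla\chi_a\cdot\nabla\varphi)(\xi\cdot\nabla\varphi)-\tfrac12(\xi\cdot\nabla\chi_a)|\nabla\varphi|^2\Big]\lesssim\int_{|\xi|>a}|\nabla\varphi|^2 .
$$
Fix a half-disc containing $\overline\Omega$ in its interior relative to $\overline\Hp$. The part of $\sigma$ outside it has impulse $O(N)$, hence energy $O(N^{4/3})$. The potential of the part inside has norm $O(N^{1/2})$ and is harmonic outside the half-disc. Its energy in $|\xi|>a$ is therefore $O(N/a^2)$.

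By Lemma \ref{lem-F}, $N'\le\int|\sigma||\Psi_*|(C-\Theta)$. Since $N\lesssim D$, we conclude that
\begin{equation}\label{ineq}
J(\omega)-\frac d{dt}\int F\omega\le(2+Ca^{-2}+C\beta)N+(1-\beta)\int|\sigma||\Psi_*|\,\Theta-2\|\varphi\|^2 .
\end{equation}
Here $\beta=\beta(a,D)\ge0$ is independent of time and tends to zero as $D\to0$ with $a$ fixed. In particular, since $\Theta\le C$ and $F$ is bounded,
\begin{equation}\label{crude}
\int_0^LJ\,dt\le CDL+C\Gamma .
\end{equation}

\emph{Averaging.} Suppose that (\ref{virial}) fails for every choice of $\eta_0$ and $C$. Then there are flows and times $L_n$ with $D_n\to0$ and
\begin{equation}\label{contra}
\int_0^{L_n}J\,dt>5D_nL_n+n(1+\Gamma_n).
\end{equation}
By (\ref{crude}) and (\ref{coercive}), $\mathcal N_n:=\int_0^{L_n}N\,dt\asymp D_nL_n\to\infty$. Consider the probability measures
$$
\pi_n=\frac1{\mathcal N_n}\Big(\int_0^{L_n}|\sigma||\Psi_*|\,dt\Big)d\xi .
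$$
A subsequence converges to a probability measure $\pi$ on the one-point compactification of $\overline\Hp$.

For $\chi\in C_c^\infty(\Hp\setminus\Sigma)$ we have $\frac d{dt}\int\chi\omega=\int\sigma(\chi_x\Psi_y-\chi_y\Psi_x)$. Integrate in time, divide by $\mathcal N_n$, and use (\ref{sup}). In the limit, $\pi/|\Psi_*|$ is a stationary solution in $\Hp\setminus\Sigma$ of the continuity equation with velocity $(\partial_y\Psi_*,-\partial_x\Psi_*)$. This velocity is smooth there. Its flow preserves $\Psi_*$ and is complete in $\Hp\setminus\Sigma$. Hence the restriction of $\pi$ to $\Hp\setminus\Sigma$ is invariant.

Outside $\overline\Omega$, the horizontal velocity $v-W+yv_y$ is negative. By Poincar\'e recurrence, $\pi$ has no mass in $\Hp\setminus\overline\Omega$. In $\Omega$, the Poincar\'e--Bendixson theorem shows that the ergodic components of $\pi$ lie on rest points and periodic orbits. At a rest point, $\Theta=0$. A periodic orbit bounds a region $O\subset\Omega$. On the orbit, $\nabla\Psi_*$ points into $O$, because $\Psi_*$ is superharmonic. Thus, over one period,
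$$
\oint\Theta\,dt=-\frac1{\Psi_*}\int_{\partial O}Y\cdot n=-\frac{2|O|}{\Psi_*}<0 .
$$
Hence $\int_\Omega\Theta\,d\pi\le0$. The upper semicontinuous extension of $\Theta$ is bounded above. It is at most $2$ on $\Sigma$, on the wall, and at infinity. Therefore $\limsup\int\Theta\,d\pi_n\le2$.

Now integrate (\ref{ineq}) and recall that $4N-2\|\varphi\|^2=4D$. We obtain
$$
\int_0^{L_n}J\,dt\le4D_nL_n+(Ca^{-2}+o(1))\,\mathcal N_n+C\Gamma_n .
$$
For large $a$ and then large $n$, this contradicts (\ref{contra}). Theorem \ref{thm1} is proved.

\section{Navier--Stokes equations for thin rings}

Let $\Pi=\{r>0,\ z>0\}$, which we regard as a subset of $\Hp$. Put $\rho=\varepsilon r$ and $\omega=-\omega_\theta=\partial_ru_z-\partial_zu_r$. By a \emph{ring solution with parameters $(\varepsilon,\mu)$} we mean a solution of (\ref{NS}) with $\nu=\varepsilon\mu$ whose vorticity is odd in $z$, decays rapidly, and satisfies $0\le\omega\le\rho$ in $\Pi$. The data (\ref{data}) generate such a solution. The vorticity equation is
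\begin{equation}\label{vort}
\omega_t+\partial_r(u_r\omega)+\partial_z(u_z\omega)=\varepsilon\mu\big[\partial_r(\omega_r+\omega/r)+\omega_{zz}\big].
\end{equation}

Fix a smooth, positive, nondecreasing function $\gamma$ on $[0,\infty)$. We require it to be constant on $[0,\frac14]$, equal to $s^{5/4}$ on $[\frac12,2]$, and equal to $s^2$ on $[4,\infty)$. With integrals over $\Pi$ in the measure $dr\,dz$, define
$$
\cK=\int\rho|u|^2,\qquad\cE=\int\rho\,\omega^2,\qquad\Gamma=\int\omega,\qquad\cP=\int\gamma(\rho)\,z\,\omega .
$$
Then $K=2\pi\cK/\varepsilon$ and $E=2\pi\cE/\varepsilon$. By (\ref{vort}), $\Gamma$ is nonincreasing. By (\ref{rate}),
\begin{equation}\label{KE}
\frac{d\cK}{dt}=-2\varepsilon\mu\cE,\qquad\frac{d}{dt}\cE^{1/2}\le\varepsilon\cK^{1/2}.
\end{equation}
Let $U[\omega]=\rho^{1/2}(u_r,u_z)$, extended by zero to $\Hp$, and let $u_*$ be the planar velocity of $\omega_*$. We measure the deviation from the dipole by
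$$
\cD=\log\frac{e_*\cP^{4/3}}{\cK},\qquad\mathsf d=\|U[\omega]-u_*(r-\varepsilon^{-1},z)\|_{L^2(\Hp)} .
$$

For $R\ge1$, the rescaled vorticity
\begin{equation}\label{scaling}
\omega^R(r,z,t)=R^{-1}\omega(R^{-3/4}r,\ R^{-3/4}z,\ t/R)
\end{equation}
defines a ring solution with parameters $(\varepsilon R^{-7/4},\mu R^{9/4})$. This scaling takes the circle $\rho=R$ to the circle $\rho=1$, and it acts on $U$ by a dilation that is unitary in $L^2$. We mark the quantities of the rescaled solution by a superscript $R$, and label them by the original time. Then
\begin{equation}\label{scaled}
\cK^R=\cK,\qquad\cE^R=R^{-3/2}\cE,\qquad\Gamma^R=R^{1/2}\Gamma,\qquad\cP^R=\int R^{5/4}\gamma(\rho/R)\,z\,\omega .
\end{equation}

\begin{lemma}\label{lem-ring}
For every measurable $\omega$ with $0\le\omega\le\rho$ and $\cP<\infty$,
\begin{equation}\label{compare}
\|U[\omega]\|_{L^2}^2\le e(\rho^{1/2}\omega)\lesssim\cP^{4/3}.
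\end{equation}
For a ring solution with $\varepsilon,\mu\le1$,
\begin{equation}\label{dP}
\frac{d\cP}{dt}\le\varepsilon\int\Big[\gamma'(\rho)(u_r^2-u_z^2)-\frac{\gamma(\rho)}{\rho}u_r^2\Big]+C\varepsilon^{3/2}\big(1+(\cK\cE)^{1/4}\big)\cP .
\end{equation}
\end{lemma}

\begin{proof}
Let $S$ be the Stokes stream function, so that $(u_r,u_z)=(S_z,-S_r)/r$. Put $\chi=(\varepsilon/r)^{1/2}S$. Integration by parts gives
$$
\cK=\int\Big(|\nabla\chi|^2+\frac{3\chi^2}{4r^2}\Big),\qquad\cK=\int\chi\,\rho^{1/2}\omega\le\|\chi\|\,e(\rho^{1/2}\omega)^{1/2}.
$$
This proves the first inequality in (\ref{compare}). Next, split $\rho^{1/2}\omega$ into its part in $\rho\le1$, which we label $j=0$, and its parts in $2^{j-1}<\rho\le2^j$, $j\ge1$. The $j$th part is bounded by $2^{3j/2}$ and has impulse $O(2^{-3j/2}\cP)$. By (\ref{basic}), its energy is $O(2^{-j}\cP^{4/3})$. Summing the square roots gives the second inequality.

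For (\ref{dP}), incompressibility gives
$$
\omega u_r=\tfrac12\partial_z(u_z^2-u_r^2)+\frac1r\partial_r(ru_ru_z),\qquad
\omega u_z=\tfrac12\partial_r(u_z^2-u_r^2)-\partial_z(u_ru_z)-\frac{u_r^2}r .
$$
Multiply (\ref{vort}) by $\gamma(\rho)z$ and integrate by parts. The velocity decays at least cubically, so there are no terms at infinity. The terms on $z=0$ vanish, and those on $r=0$ are nonpositive. What remains is the integral in (\ref{dP}), together with
$$
\varepsilon^2\int\Big(\gamma''-\frac{\gamma'}\rho\Big)z\,(\varepsilon\mu\,\omega-u_ru_z)\lesssim\varepsilon^3\cP+\varepsilon^2\int\rho z|u|^2 .
$$
Another integration by parts gives $\int\rho z|u|^2=\varepsilon\int zS\omega\lesssim\|S/r\|_{L^\infty}\cP$. The function $|S|/r$ is the modulus of the vector potential of $u$. Agmon's inequality in $\R^3$ bounds it by $C(KE)^{1/4}\lesssim\varepsilon^{-1/2}(\cK\cE)^{1/4}$.
\end{proof}

At $\rho=1$, the integrand in (\ref{dP}) is $\frac14(u_r^2-5u_z^2)$. This is the origin of the functional $J$.

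\section{Dynamics of a viscous dipole on a bounded time interval}

The next lemma is the rigorous form of (\ref{heuristic}). The quantities in it include all the vorticity that the dipole has shed earlier.

\begin{lemma}\label{lem-step}
Fix $B_0>0$. There is $C_1>0$ and, for every sufficiently small $\eta>0$, there is $\delta_0\in(0,1)$ with the following property. Given $B>0$ and $\delta_-\in(0,\delta_0]$, one can find $L,\varepsilon_0>0$ such that the following holds. Let $\varepsilon\le\varepsilon_0$, $\mu\le1$, and $\delta\in[\delta_-,\delta_0]$, and let a ring solution satisfy
\begin{equation}\label{hyp}
\Gamma\le B,\qquad\cE\le B_0,\qquad|\cK-e_*|\le\delta,\qquad\cD\le\delta,\qquad\mathsf d\le\eta\qquad\mbox{at }t=0 .
\end{equation}
Then there is $R$ with $\frac12W\varepsilon L\le R-1\le2W\varepsilon L$ such that
\begin{equation}\label{step}
\mathsf d^R(L)\le\eta,\qquad\cD^R(L)\le\cD(0)+(R-1)(2\delta+C_1\mu).
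\end{equation}
\end{lemma}

\begin{proof}
Below, $\beta$ denotes various positive numbers that tend to zero with $\eta+\delta_0$. The length $L$ will be large, depending on $B$ and $\delta_-$. With $L$ fixed, suppose that the conclusion fails along a sequence of solutions with $\varepsilon_n\to0$. We may assume that $\delta_n\to\delta$, that $\mu_n\to\mu$, and that $\cK_n(0)$ and $\cP_n(0)$ converge. Since $0\le\gamma'\lesssim\rho$, formulas (\ref{KE}) and (\ref{dP}) give, on $[0,L]$,
\begin{equation}\label{slow}
\cE_n\le2B_0,\qquad\cK_n(t)=\cK_n(0)+O(\varepsilon_n),\qquad\cP_n(t)\le\cP_n(0)+O(\varepsilon_n).
\end{equation}

\emph{The planar limit.} Use the coordinates $x=r-\varepsilon_n^{-1}$, $y=z$. The vorticities $\omega_n$ are locally bounded, and the fields $U_n=U[\omega_n]$ are bounded in $L^2$. The planar divergence of $u_n$ is $-u_{n,r}/r$. Elliptic estimates, after reflection in the wall, bound $u_n$ in $W^{1,p}_{\rm loc}(\overline\Hp)$ for every finite $p$. By (\ref{vort}), $\omega_n$ is equicontinuous in time as a distribution in $\Hp$.

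Along a subsequence, $\omega_n(t)$ therefore converges locally weak-$*$ to some $\bar\omega(t)$ for every $t\in[0,L]$. The limit has $0\le\bar\omega\le1$, circulation at most $B$, and finite impulse. Every weak limit of $U_n(t)$ lies in $L^2$, is divergence-free and tangent to the wall, and has curl $\bar\omega(t)$. It is thus the planar velocity $\bar u(t)$ of $\bar\omega(t)$, and the convergence is locally uniform.

Passing to the limit in (\ref{vort}), we see that $\bar\omega$ solves the Euler equations in $\Hp$. The normal velocity is $O(y|\log y|)$ near the wall, so the weak formulation extends to test functions that do not vanish there. Hence $\bar\omega$ is an Euler flow. Denote its impulse and energy by $I$ and $e$.

\emph{The part that escapes from the limit.} Set
$$
p=\lim\cP_n(0)-I\ge0,\qquad k=\lim\cK_n(0)-e\ge0 .
$$
Let $B_a=\{|\xi|<a\}$, and let $n\to\infty$ and then $a\to\infty$. By (\ref{slow}), at each time the part of $\cP_n$ outside $B_a$ is asymptotically at most $p$, and the part of $\cK_n$ outside $B_a$ tends to $k$. We claim that
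\begin{equation}\label{tail}
k\lesssim p^{4/3}.
\end{equation}
At $t=0$, the argument above shows that $U[\omega_n1_{B_a}]$ converges weakly to the planar velocity of $\bar\omega1_{B_a}$. The convergence is strong by the first inequality in (\ref{compare}). Apply the second inequality to the rest of $\omega_n$. This gives
$$
k^{1/2}=\lim\|U_n-\bar u\|_{L^2}\le e(\bar\omega1_{B_a^c})^{1/2}+C\big(p+I(\bar\omega1_{B_a^c})\big)^{2/3}.
$$
Letting $a\to\infty$ proves (\ref{tail}).

Since $\|\bar u(0)-u_*\|_{L^2}\le\eta$, we have $e\ge e_*-\beta$, and hence $I\ge1-\beta$. The bounds on $\cD$ and $\cK$ give $I+p\le1+\beta$. Thus $p\le\beta$. Put $\bar\delta=\log(e_*I^{4/3}/e)\ge0$. Then
$$
\delta\ge\lim\cD_n(0)=\bar\delta+\tfrac43\log(1+p/I)-\log(1+k/e).
$$
Together with (\ref{tail}), this yields
\begin{equation}\label{budget}
\bar\delta+\tfrac43p\le(1+\beta)\delta,\qquad k\le\beta\delta,\qquad|I-1|\lesssim\delta .
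\end{equation}

\emph{Motion of the dipole.} Theorem \ref{thm1} applies to the Euler flow $\bar\omega(I^{1/3}\xi,t)$, whose deficit is $D\le\frac12e_*\bar\delta=\frac34W\bar\delta$. Let $X$ be the position of the dipole at time $L$, after this dilation is undone. Then
\begin{equation}\label{fromthm}
|X-WL|\le\beta L+C,\qquad\int_0^LJ(\bar\omega)\,dt\le(1+\beta)\tfrac{15}4W\bar\delta L+C(1+B).
\end{equation}
Take $R_n=1+\varepsilon_nX$. For large $L$, this lies in the required range. Since $R_n\to1$,
$$
\lim\,\mathsf d_n^{R_n}(L)^2=\|\bar u(L)-u_*(x-X,y)\|_{L^2}^2+k .
$$
By (\ref{orbital}) and (\ref{budget}), the right side tends to zero with $\delta_0$, uniformly in $L$ and $B$. We choose $\delta_0$ so that it is less than $\eta^2$. This proves the first bound in (\ref{step}) for large $n$.

\emph{Growth of the deficit.} The integrand in (\ref{dP}) converges locally to $\frac14(\bar u_1^2-5\bar u_2^2)$ and is everywhere at most $C\rho|u_n|^2$. By Fatou's lemma,
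$$
\limsup\frac{\cP_n(L)-\cP_n(0)}{\varepsilon_n}\le\frac14\int_0^LJ(\bar\omega)\,dt+CkL .
$$
For $R\ge1$, the derivative $\partial_R[R^{5/4}\gamma(\rho/R)]$ vanishes when $R/2\le\rho\le2R$. Elsewhere it is at most $\frac54R^{1/4}\gamma(\rho)$. Thus only the escaping part contributes to the change of weight, and
$$
\limsup\frac{\cP_n^{R_n}(L)-\cP_n(L)}{\varepsilon_n}\le\frac54\,pX .
$$
By (\ref{KE}), $-\log\cK_n$ increases by at most $C\varepsilon_n\mu_nL$, where $C$ depends on $B_0$. Add these estimates, and use the concavity of the logarithm, (\ref{fromthm}), and (\ref{budget}). We find
\begin{align*}
\limsup\frac{\cD_n^{R_n}(L)-\cD_n(0)}{\varepsilon_n}
&\le(1+\beta)\tfrac54WL\big(\bar\delta+\tfrac43p\big)+CkL+C\mu L+C(1+B)\\
&\le\tfrac32WL\delta+C\mu L+C(1+B).
\end{align*}
Choose $L$ so large that $X\ge\frac9{10}WL$ and $C(1+B)\le\frac1{10}WL\delta_-$. With $C_1=2C/W$, the last line is strictly less than $X(2\delta+C_1\mu)$. Hence the second bound in (\ref{step}) also holds for large $n$, which is a contradiction.
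\end{proof}

\section{Proof of Theorem \ref{thm2}}

We apply Lemma \ref{lem-step} repeatedly, starting from $t_0=0$ and $R_0=1$. At the $j$th step, we shift the time $t_j$ to zero and rescale by (\ref{scaling}) with the factor $R_j$. The parameters become $\varepsilon_j=\varepsilon R_j^{-7/4}$ and $\mu_j=\mu R_j^{9/4}$. With the number $R$ given by the lemma, we set
$$
R_{j+1}=RR_j,\qquad t_{j+1}=t_j+L/R_j .
$$

\emph{Choice of the constants.} As long as the iteration is defined,
$$
\tfrac12WR_j^{1/4}\le\frac{R_{j+1}-R_j}{\varepsilon(t_{j+1}-t_j)}\le2WR_j^{1/4}.
$$
For $\varepsilon L\le1$, this implies
\begin{equation}\label{radius}
R_j^{3/4}\asymp1+\varepsilon t_j .
\end{equation}
For small $\varepsilon$, the data (\ref{data}) satisfy $\Gamma(0),\cE(0)\le2|\Omega|$ and $\cK(0)\le2e_*$. Hence (\ref{KE}), (\ref{scaled}), and (\ref{radius}) give
\begin{equation}\label{free}
\cE^{R_j}(t_j)\le B_0,\qquad0\le\cK(0)-\cK(t_j)\le C_2\mu_j,\qquad\Gamma^{R_j}(t_j)\le2|\Omega|R_j^{1/2},
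\end{equation}
where $B_0$ and $C_2$ depend only on $\omega_*$. We use this $B_0$ in Lemma \ref{lem-step}.

We take $\eta$ so small that, for small $\varepsilon$,
\begin{equation}\label{lower}
\mathsf d\le\eta\quad\Longrightarrow\quad\cE\gtrsim1\quad\mbox{and}\quad\|\omega\|_{L^\infty}\gtrsim1 .
\end{equation}
To see that this is possible, test $\omega$ against a fixed nonnegative bump supported in the translate of $\Omega$, and integrate by parts. The choice of $\eta$ fixes $\delta_0$. Put $C_3=\max\{4C_1,1+C_2\}$. None of these constants depends on $\Rey$.

\emph{Choice of the data.} Fix $\zeta$ and let $\varepsilon\to0$. As in the proof of (\ref{tail}), the translate of $U[\omega(0)]$ converges strongly in $L^2$ to the planar velocity of $\zeta$. Also $\cP(0)\to I(\zeta)$ and $\cE(0)\to\int\zeta^2$. By taking $\zeta$ close to $1_\Omega$ in $L^1$, and then $\varepsilon$ small, we can therefore make
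$$
|\cK(0)-e_*|,\qquad|\cD(0)|,\qquad\mathsf d(0),\qquad\big|\cE(0)-|\Omega|\big|
$$
as small as we wish. We have $M=\varepsilon$, so the prescribed Reynolds number is obtained by setting $\nu=\varepsilon\mu$ with
$$
\mu=\frac1{\Rey}\Big(\frac{\cK(0)}{\cE(0)}\Big)^{3/2}.
$$
Thus $T_0\asymp1/\varepsilon$ and $\mu_-\le\mu\lesssim\mu_-$, where $\mu_-=\frac12(e_*/|\Omega|)^{3/2}/\Rey$.

Take $L$ and $\varepsilon_0$ from Lemma \ref{lem-step} with $B=2|\Omega|\mu_-^{-2/9}$ and $\delta_-=C_3\mu_-$. They depend only on $\Rey$. Finally, choose $\zeta$ and $\varepsilon\le\varepsilon_0$ so that $\varepsilon L$ is small and
$$
|\cK(0)-e_*|\le\mu_-,\qquad\cD(0)\le\mu_-,\qquad\mathsf d(0)\le\eta .
$$

\emph{The induction.} We claim that
\begin{equation}\label{induction}
\mathsf d^{R_j}(t_j)\le\eta,\qquad\cD^{R_j}(t_j)\le C_3\mu_j
\end{equation}
up to and including the first index $j_*$ with $C_3\mu_{j_*}>\delta_0$. This holds for $j=0$. Suppose that it holds for some $j$ with $C_3\mu_j\le\delta_0$. Then $\mu_j\le1$ and $R_j\le\mu_-^{-4/9}$. By (\ref{free}), the hypotheses (\ref{hyp}) hold with $\delta=C_3\mu_j$. Lemma \ref{lem-step} gives the first bound at the next step, and also
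$$
\cD^{R_{j+1}}(t_{j+1})\le C_3\mu_j+(R-1)(2C_3+C_1)\mu_j\le C_3\mu_j\big(1+\tfrac94(R-1)\big)\le C_3\mu_jR^{9/4}=C_3\mu_{j+1}.
$$
This proves (\ref{induction}). The index $j_*$ is finite, because $R_{j+1}-R_j\ge\frac12W\varepsilon LR_j^{-3/4}$.

\emph{Conclusion.} Put $T_*=t_{j_*}$. Then $\mu_{j_*}\asymp1$, so $R_{j_*}\asymp\Rey^{4/9}$. By (\ref{radius}), $T_*\asymp T_0\,\Rey^{1/3}$ for large $\Rey$. For $j\le j_*$, it follows from (\ref{induction}), (\ref{lower}), and the scaling that
$$
\cE(t_j)\gtrsim R_j^{3/2}\asymp(1+\varepsilon t_j)^2,\qquad\|\omega(t_j)\|_{L^\infty}\gtrsim R_j .
$$
Since $\|\omega(0)\|_{L^\infty}\le2$, the second inequality gives the stated growth of the vorticity. For $t_j\le t\le t_{j+1}$, (\ref{KE}) gives $\cE^{1/2}(t)\ge\cE^{1/2}(t_{j+1})-C\varepsilon L$. Hence $\cE(t)\gtrsim(1+\varepsilon t)^2$ on all of $[0,T_*]$, which is (\ref{main}). Finally,
$$
\cK(0)-\cK(T_*)=2\varepsilon\mu\int_0^{T_*}\cE\,dt\gtrsim\mu(\varepsilon T_*)^3\gtrsim1 .
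$$
This completes the proof of Theorem \ref{thm2}.

\end{document}
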